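\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,xspace,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\CONGEST}{\ensuremath{\mathsf{CONGEST}}\xspace}
\newcommand{\LOCAL}{\ensuremath{\mathsf{LOCAL}}\xspace}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Db}{\tilde{\Delta}}

\title{Deterministic Distributed Dominating Set Approximation:\\
Faster CONGEST Algorithms and a Tight Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give two deterministic \CONGEST algorithms that approximate minimum dominating set within a factor $(1+\eps)(1+\ln(\Delta+1))$, for any constant $\eps>0$. The first takes $O(\log^2\Delta)+\tilde O(\log^{8/5}n)$ rounds. This is $O(\log^2 n)$ and, as a function of $n$, matches the best known randomized \CONGEST algorithms. The second takes $O(\log^3\Delta+\log^* n)$ rounds. We prove that its dependence on $\Delta$ is optimal: every deterministic $O(\log\Delta)$-approximation algorithm with runtime $g(\Delta)+O(\log^* n)$ has $g(\Delta)=\Omega(\log^3\Delta)$, even in the \LOCAL model.
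\end{abstract}

\section{Introduction \& Related Work}

The minimum dominating set (MDS) problem asks for a smallest set of nodes that meets the inclusive neighborhood of every node of a graph. On $n$-node graphs of maximum degree $\Delta$, the greedy algorithm has ratio $1+\ln(\Delta+1)$, and improving the leading constant is NP-hard \cite{DS14}. Randomized distributed algorithms reach this ratio quickly. Jia, Rajaraman, and Suel \cite{JRS02} obtained an $O(\log\Delta)$-approximation in $O(\log n\log\Delta)$ rounds of the \CONGEST model. Kuhn, Moscibroda, and Wattenhofer \cite{KMW06} obtained ratio $(1+\eps)(1+\ln(\Delta+1))$ in $O(\eps^{-4}\log^2\Delta)$ rounds, by solving the linear relaxation deterministically and then rounding at random.

Deurer, Kuhn, and Maus \cite{DKM19} derandomized the rounding. They kept the ratio and gave two \CONGEST algorithms, with runtimes $2^{O(\sqrt{\log n\log\log n})}$ and $O(\Delta\poly\log\Delta+\poly\log\Delta\cdot\log^* n)$. The network decompositions of \cite{RG20,GGR21} later reduced the first bound to $\poly\log n$. The fastest deterministic \CONGEST algorithm so far is due to Faour, Ghaffari, Grunau, Kuhn, and Rozho\v{n} \cite{FGGKR23}. It uses local rounding and takes $\tilde O(\log^3\Delta+\log^* n)$ rounds, but its ratio is only $O(\log\Delta)$. (We write $\tilde O(f)$ for $O(f\poly\log f)$.)

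On the negative side, any polylogarithmic ratio needs $\Omega(\log\Delta/\log\log\Delta)$ rounds \cite{KMW16}, and the additive $\log^* n$ is necessary \cite{LW08}. For ratio $(1-\eps)\ln\Delta$, Fleming, Hopkins, and Yoshida \cite{FHY26} proved a lower bound that is logarithmic in $n$ for fixed $\Delta$. None of these results explains the gap between the deterministic $\log^3\Delta$ and the randomized $\log^2\Delta$. The gap comes from local rounding, which spends about $\log^2\Delta$ rounds on each of $\log\Delta$ rounding steps. For matchings, Ghaffari and Grunau \cite{GG26} recently reduced the cost of rounding to $\tilde O(\log^{3/2}\Delta)$, so one might hope for a similar gain for MDS.

\subsection{Contributions}

Our first result improves the main theorem of \cite{DKM19}. As a function of $n$, it is also faster than the algorithm of \cite{FGGKR23} by a logarithmic factor.

\begin{theorem}\label{thm:n}
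For every constant $\eps>0$, a deterministic \CONGEST algorithm computes a $(1+\eps)(1+\ln(\Delta+1))$-approximation of MDS in
\[
O\big(\log^2\Delta+(\log\Delta)^{1/3}(\log n\log\log n)^{4/3}\big)
\]
rounds. This is at most $O(\log^2\Delta)+\tilde O(\log^{8/5}n)$, and in particular $O(\log^2 n)$.
\end{theorem}

If $\log\Delta\ge(\log n\log\log n)^{4/5}$, the runtime is $O(\log^2\Delta)$, the same as that of the randomized algorithm of \cite{KMW06}. For small degrees we have the following bound.

\begin{theorem}\label{thm:delta}
For every $\eps\in[1/n,1]$, a deterministic \CONGEST algorithm computes a $(1+\eps)(1+\ln(\Delta+1))$-approximation of MDS in $O(\eps^{-1}\log^3\Delta+\eps^{-4}\log^2\Delta+\log^* n)$ rounds.
\end{theorem}

Both algorithms use only polynomial local computation. It is natural to ask for a single algorithm with runtime $O(\log^2\Delta+\log^* n)$. We show that none exists.

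\begin{theorem}\label{thm:lower}
Let $\Delta$ be sufficiently large, $1\le\rho\le\Delta^{1/10}$, and $n\ge\exp(\exp(\exp(\exp\Delta)))$. Every deterministic \LOCAL algorithm that computes a $\rho$-approximation of MDS on all $n$-node graphs of maximum degree $\Delta$ with identifiers $1,\dots,n$ needs
\[
\Omega\left(\frac{\log^3\Delta}{\log^2(2+\rho/\log\Delta)}\right)
\]
rounds.
\end{theorem}

The smallest $n$ allowed here has $\log^* n=\log^*\Delta+O(1)$. Hence Theorems~\ref{thm:delta} and~\ref{thm:lower} determine the dependence on $\Delta$.

\begin{corollary}
Among deterministic algorithms with runtime $g(\Delta)+O(\log^* n)$, the best possible $g$ is $\Theta(\log^3\Delta)$. This holds in \CONGEST and in \LOCAL, for ratio $(1+\eps)(1+\ln(\Delta+1))$ with constant $\eps>0$ as well as for ratio $O(\log\Delta)$.
\end{corollary}

\subsection{Our Proofs in a Nutshell}

\paragraph{Rounding in small portions.} We round $\eta$ times a fractional solution repeatedly, each time for the nodes that are still undominated. One repetition can be analyzed with pairs of nodes, and its loss is of second order in $\eta$. The rounding method is that of \cite{GK21,FGGKR23}, and splitting a hitting set problem into pairwise steps also appears in \cite{GGHIR23}. Our variant loses nothing on linear terms and needs only short messages. This gives Theorem~\ref{thm:delta}.

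\paragraph{Clusterings (runtime as a function of $n$).} Rounding is fast if the fractional values have few bits. As Ghaffari and Grunau \cite{GG23} did in the \LOCAL model, we first remove most bits inside clusters of small radius. The clusters are defined by head starts \cite{MPX13}, which were chosen deterministically in \cite{GGHIR23,GG23}. We do not construct one partition in which every node sees few clusters. Instead we construct a \emph{sequence} of partitions such that each node sees few clusters in \emph{most} of them, which is possible with short messages. As in \cite{DKM19}, each cluster then fixes a random seed by conditional expectations. We pipeline this over all partitions and average the results.

\paragraph{The lower bound.} Consider the probability that a node joins the dominating set, given its radius-$t$ view. As $t$ grows, this is a martingale. For a given algorithm, we construct a random labeled tree in which the martingales of the neighbors of a node move up and down together. Since the martingales depend on the distribution, the construction uses Brouwer's fixed point theorem. A martingale that grows from about $1/\Delta$ to $1$ in few steps must make large moves. If the moves are aligned, too many nodes stay undominated. We then transfer the tree to finite graphs with unique identifiers.

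\subsection{Outline}
Section~\ref{sec:model} fixes notation and states the two results that we import. Section~\ref{sec:alg} proves Theorems~\ref{thm:n} and~\ref{thm:delta}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Section~\ref{sec:concl} lists what remains open.

\section{Model \& Notation}\label{sec:model}

\paragraph{Models.} The network is a graph $G=(V,E)$, not necessarily connected. Nodes have distinct $O(\log n)$-bit identifiers, know $n$ and $\Delta\ge2$, and communicate with their neighbors in synchronous rounds. Messages are unbounded in the \LOCAL model and have $O(\log n)$ bits in the \CONGEST model.

\paragraph{Notation.} We write $N(v)$ for the inclusive neighborhood of $v$, $\Db=\Delta+1$, and $x(A)=\sum_{v\in A}x_v$. A \emph{fractional dominating set} (FDS) is a vector $x\in[0,1]^V$ with $x(N(v))\ge1$ for all $v$. Its size is $x(V)$. The minimum size $\OPT^*$ satisfies $n/\Db\le\OPT^*\le\OPT$, where $\OPT$ is the domination number. A vector is \emph{$m$-dyadic} if its entries are multiples of $2^{-m}$. Given an FDS $x$, each node $e$ fixes a minimal set $A_e\subseteq N(e)$ with $x(A_e)\ge1$. Then $1\le x(A_e)\le2$.

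\begin{lemma}[\cite{KMW06}]\label{lem:lp}
For $1/\poly(n)\le\eps\le1$, a deterministic \CONGEST algorithm computes an $O(\log(\Delta/\eps))$-dyadic FDS of size at most $(1+\eps)\OPT^*$ in $O(\eps^{-4}\log^2\Delta)$ rounds.
\end{lemma}
\begin{proof}
Run the algorithm of \cite{KMW06} with accuracy $\eps/2$ and round all values up to multiples of $2^{-m}$, where $m=\lceil\log(2\Db/\eps)\rceil$. This adds at most $\eps n/(2\Db)\le\eps\,\OPT^*/2$.
\end{proof}

\begin{lemma}[Expander walks, {\cite{Gil98}; see \cite[Theorem~4.22]{Vad12}}]\label{lem:walk}
For every constant $\eps>0$ there is a polynomial-time map from $2b+O(r)$ random bits to strings $\sigma_1,\dots,\sigma_r\in\{0,1\}^{2b}$ with the following properties. Each $\sigma_i$ is uniform. For each set $B\subseteq\{0,1\}^{2b}$ of density at most $\eps$, more than $2\eps r$ of the strings lie in $B$ with probability at most $2e^{-\Omega(r)}$.
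\end{lemma}

\section{Dominating Set Approximation}\label{sec:alg}

\subsection{Abstract Deterministic Rounding}

We apply the same rounding to nodes and to clusters, so we state it abstractly. There are $\poly(n)$ \emph{variables} and \emph{constraints}. A constraint $e$ has a set $A_e$ of variables and an integer penalty $0\le y_e\le\poly(n)$. Variables have labels of $O(\log n)$ bits that are distinct within each $A_e$. In one \emph{exchange}, each variable sends one $O(\log n)$-bit message to all its constraints. Then each constraint sends an $O(\log n)$-bit integer to each of its variables, and each variable learns the sum of the integers sent to it. Throughout, $2\le m=O(\log n)$.

\begin{lemma}[Pairwise Rounding]\label{lem:pair}
Let the labels have at most $2^m$ bits, and let $z$ be an $m$-dyadic vector with entries in $[0,1]$. Let
\[
L(z)=\sum_v\alpha_vz_v,\qquad Q(z)=\sum_e y_e\sum_{\{u,v\}\subseteq A_e}z_uz_v,
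\]
where $v$ knows the rational number $\alpha_v$. With $O(m^2)$ exchanges one can compute a $0/1$ vector $z'$ with $L(z')+Q(z')\le L(z)+2Q(z)$.
\end{lemma}
\begin{proof}
Give each pair the weight $W_{uv}=z_uz_v\sum_{e:\,u,v\in A_e}y_e$ and let $W_v=\sum_{u\ne v}W_{uv}$, so that $\sum_vW_v=2Q(z)$. In one exchange, $v$ can learn the total weight of its pairs that satisfy a given condition on the messages of the two variables.

\medskip\noindent\textbf{Claim:} With $O(m)$ exchanges one can color the variables with $O(m)$ colors so that the monochromatic pairs have total weight at most $Q(z)/(2m)$.

\medskip
We follow \cite{Kuh09,BEG18,GK21}. Suppose that the labels have $g\le2^m$ bits. Take a prime $q\in[8mg,16mg]$ and read the label of $v$ as a polynomial $P_v$ of degree less than $g$ over $\F_q$. For $a\in\F_q$, consider the weight of the pairs $uv$ with different labels and $P_u(a)=P_v(a)$. Its average over $a$ is at most $gW_v/q\le W_v/(8m)$. By binary search, always keeping the half with the smaller average, $v$ finds a point $a_v$ that is no worse than the average. This takes $O(\log q)=O(m)$ exchanges. The new label of $v$ is $(a_v,P_v(a_v))$. A pair whose labels become equal is counted at both ends, so such pairs have total weight at most $Q(z)/(8m)$. One such step leaves labels of $O(m)$ bits, and a second step leaves $O(m^4)$ possible labels.

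Now take a prime $q=\Theta(m)$ with $q\ge64m$ and $q^4$ at least the number of labels. Assign distinct monic polynomials of degree $4$ over $\F_q$ to the labels. In step $a=0,\dots,q-1$, every uncolored $v$ tries the color $P_v(a)$. It conflicts with each $u$ that has a different label and that tries or already has this color. It keeps the color if its conflicts have weight at most $8W_v/q$. Each $u$ conflicts with $v$ in at most $3$ steps while uncolored and in at most $4$ steps afterwards, so $v$ gets colored. A monochromatic pair with different labels is a conflict of the variable that was colored last. These pairs thus have weight at most $16Q(z)/q\le Q(z)/(4m)$. Adding the three contributions proves the claim.

\medskip
Let $\lambda_j=(1+1/(2m))^j$. For $j=m,\dots,1$, we turn a $j$-dyadic vector $z$ into a $(j-1)$-dyadic one. Compute the coloring of the claim for $z$ and go through its colors. Every variable of the current color whose value is an odd multiple of $2^{-j}$ moves by $\pm2^{-j}$. It chooses the direction in which the current partial derivative of $L+\lambda_{j-1}Q$ is nonpositive. This function is multilinear of degree two, the first-order terms of its change are nonpositive, and $v$ moves by at most $z_v$. So over all colors, the function grows by at most $\lambda_{j-1}$ times the monochromatic weight. Its new value is therefore at most $L(z)+\lambda_jQ(z)$. The lemma follows from $\lambda_m\le2$ and $\lambda_0=1$.
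\end{proof}

A set $S$ of variables \emph{misses} $e$ if $S\cap A_e=\emptyset$.

\begin{lemma}[Hitting]\label{lem:hit}
Let the labels have at most $2^m$ bits, and let each variable have a cost $w_v\ge0$. Let $0<\eta\le1/4$, and let $z$ be $m$-dyadic with entries in $[0,1]$ and $\eta\le z(A_e)\le2\eta$ for all $e$. For every integer $I\ge1$, $O(Im^2)$ exchanges suffice to compute a set $S$ with
\[
w(S)+\sum_{e\text{ missed by }S}y_e\;\le\; I\sum_vw_vz_v+(1-\eta+\eta^2)^I\sum_ey_e .
\]
\end{lemma}
\begin{proof}
Let $\gamma=1-\eta+\eta^2$ and let $U_0$ be the set of all constraints. For $i=1,\dots,I$, apply Lemma~\ref{lem:pair} to $z$ and the constraints in $U_{i-1}$, with
\[
\alpha_v=\gamma^{i-I}w_v-\sum_{e\in U_{i-1}:\,v\in A_e}y_e .
\]
Let $S_i$ be the support of the output $z'$, and let $U_i\subseteq U_{i-1}$ consist of the constraints that $S_i$ misses. For integers $k\ge0$, the number $1-k+\binom k2$ is nonnegative, and it is $1$ for $k=0$. Hence
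\begin{align*}
\gamma^{i-I}w(S_i)+y(U_i)&\le y(U_{i-1})+L(z')+Q(z')\\
&\le\gamma^{i-I}\sum_vw_vz_v+\sum_{e\in U_{i-1}}y_e\big(1-z(A_e)+z(A_e)^2\big).
\end{align*}
As $1-s+s^2$ decreases on $[0,1/2]$, the last sum is at most $\gamma\,y(U_{i-1})$. Multiply by $\gamma^{I-i}$, sum over $i$, and take $S=\bigcup_iS_i$.
\end{proof}

\begin{lemma}[Rounding an FDS]\label{lem:fds}
Suppose we are given an $m$-dyadic FDS $x$ and node labels of at most $2^m$ bits that are distinct within each $N(v)$. Let $\eta=2^{-j}\le1/4$ with $j=O(\log n)$. A dominating set of size at most $(1+2\eta)(1+\ln\Db)\,x(V)$ can be computed deterministically in $O(\eta^{-1}(m+j)^2\log\Delta)$ rounds of \CONGEST.
\end{lemma}
\begin{proof}
Each node is both a variable and a constraint, with the set $A_e$ from Section~\ref{sec:model}. An exchange takes two rounds. Apply Lemma~\ref{lem:hit} with unit costs and penalties, $z=\eta x$, and $I=\lceil\ln\Db/(\eta-\eta^2)\rceil$. Add all missed nodes to $S$. The result is a dominating set of size at most
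\[
I\eta\,x(V)+\frac n\Db\le\Big(\frac{\ln\Db}{1-\eta}+\eta+1\Big)x(V)\le(1+2\eta)(1+\ln\Db)\,x(V).\qedhere
\]
\end{proof}

\subsection{Sparsification via Clusterings}

In this subsection, $\eps\le1/8$ is a fixed power of two on which hidden constants may depend, and $n$ is large. We also fix an integer $J$ with $\log\log n\le J\le\log n$.

Given \emph{head starts} $h\colon V\to\{0,\dots,T\}$, let $\mu(v)=\max_c\,(h(c)-d_G(c,v))\in[0,T]$. Node $v$ joins the cluster of the maximizing \emph{center} $c$ with the smallest identifier. Suppose $v\neq c$, and let $u$ follow $v$ on a shortest path to $c$. Then $\mu(u)=\mu(v)+1$, and every maximizer for $u$ is a maximizer for $v$. So $u$ also joins $c$, and $v$ can take $u$ as its parent. Each cluster thus has a spanning tree of depth at most $T$. Flooding the best pair of value and identifier computes these trees in $O(T)$ rounds.

\begin{lemma}[Clustering]\label{lem:cluster}
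There are powers of two $T=\Theta(\log n/J)$ and $K=2^{O(J)}$ with the following property. Call a node $e$ \emph{crowded} in a clustering if $N(e)$ meets at least $K$ clusters. In $O((\log n\log\log n)^2/J)$ rounds of \CONGEST one can deterministically compute head starts $h_1\le\dots\le h_T\le T$ such that every node is crowded in at most $\eps T$ of the $T$ clusterings.
\end{lemma}
\begin{proof}
Let $\lambda=2^{16/\eps}$. Choose constants $I$ with $(13/16)^I\le1/(4\lambda)$ and $g\ge I\lambda$, where $g$ is a power of two. Let $K=(2g)^J$, and let $T$ be the smallest power of two with $TJ\ge\log(2n)$. Each node $v$ has counters $\ell(v)$ and $\phi(v)$, initially $0$. We use the potential
\[
\Phi=\sum_v\big(\lambda^{\ell(v)}+\lambda^{\phi(v)}\big).
\]

\noindent\textbf{The algorithm:} Phase $t=1,\dots,T$ starts by setting $h_t(c)=\lfloor6\ell(c)/J\rfloor$ and computing the clustering. Each crowded node $e$ picks a set $B_e$ of $K$ clusters that meet $N(e)$. Then the following step is executed $J$ times.

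The variables are the clusters. A cluster with center $c$ has cost $\lambda^{\ell(c)}$ and is labeled by the identifier of $c$. Each crowded $e$ splits $B_e$ into $n_e=|B_e|/g$ groups of size $g$. Each group is a constraint with penalty $2\lambda^{\phi(e)}/n_e$. (Scaling all costs and penalties by $K$ makes them integers.) Apply Lemma~\ref{lem:hit} with $\eta=1/4$, all $z_v=1/(4g)$, and the constant $I$ to obtain $S$. The center $c$ of each cluster in $S$ increments $\ell(c)$. If at least half of the groups of $e$ meet $S$, then $e$ \emph{succeeds} and replaces $B_e$ by a subset of $B_e\cap S$ of size $|B_e|/(2g)$. Otherwise $e$ \emph{fails} and increments $\phi(e)$. By the choice of $K$, we have $|B_e|\ge2g$ at the start of every step.

\smallskip\noindent\textbf{Bounding the counters:} By Lemma~\ref{lem:hit}, the cost of $S$ plus the penalty of the missed groups is at most $\Phi/\lambda$. The missed groups of a failing node $e$ have penalty at least $\lambda^{\phi(e)}$. So a step at most doubles $\Phi$, and $\Phi\le2n\cdot2^{TJ}\le2^{2TJ}=\poly(n)$ at all times. All counters are therefore at most $\eps TJ/8$. All head starts are at most $3\eps T/4$, including the values $h_{T+1}$ defined by the final counters.

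\smallskip\noindent\textbf{Bounding the crowded phases:} A node $e$ fails more than $J/2$ times in at most $\eps T/4$ phases. Consider any other phase $t$ in which $e$ is crowded, and take a cluster in the final set $B_e$. The counter $\ell(c)$ of its center grew by at least $J/2$, so $h_{t+1}(c)\ge h_t(c)+3$. The cluster contains some $v\in N(e)$. Writing $\mu_t$ for the function $\mu$ of $h_t$, we get
\[
\mu_{t+1}(e)\ge\mu_t(v)+2\ge\mu_t(e)+1 .
\]
Since $\mu_t(e)$ is nondecreasing in $t$ and lies in $[0,3\eps T/4]$, there are at most $3\eps T/4$ such phases.

\smallskip\noindent\textbf{Runtime:} An exchange takes $O(T)$ rounds. Each center broadcasts its message in its tree, and all nodes pass it to their neighbors. Each $e$ sends its integer for a cluster $C$ to one node of $N(e)\cap C$, and these integers are added up along the tree. The groups of $e$ are disjoint, so $e$ has only one integer per cluster. There are $TJ=O(\log n)$ steps, and each uses Lemma~\ref{lem:hit} with $m=O(\log\log n)$.
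\end{proof}

\begin{lemma}[Sparsification]\label{lem:sparse}
Given the clusterings of Lemma~\ref{lem:cluster} and an $O(\log n)$-dyadic FDS $x$, one can deterministically compute an $O(J)$-dyadic FDS of size at most $(1+8\eps)(x(V)+1/n)$ in $O(T\log n)$ rounds of \CONGEST.
\end{lemma}
\begin{proof}
Let $F=2K^2/\eps^3$. Choose $b=O(\log n)$ such that $x$ is $b$-dyadic and identifiers have at most $b$ bits. For $\sigma=(\alpha,\beta)\in\F_{2^b}^2$, read $\alpha\cdot\mathrm{ID}(v)+\beta$ as a $b$-dyadic number $\xi_v\in[0,1)$, and let
\[
z_v(\sigma)=\lfloor Fx_v+\xi_v\rfloor/F .
\]
For uniform $\sigma$, these values are pairwise independent, with mean $x_v$ and variance at most $x_v/F$. By Chebyshev's inequality, for any $A\subseteq A_e$, the sum of $z_v(\sigma)$ over $A$ is below $x(A)-\eps/K$ with probability at most $2K^2/(F\eps^2)=\eps$.

Let $r=\Theta(\log n)$ be a sufficiently large power of two. Each cluster $C$ of each clustering $t$ has a seed of $O(\log n)$ bits, which defines $\sigma_1,\dots,\sigma_r$ by Lemma~\ref{lem:walk}. For $v\in C$, let $z^t_v$ be the average of the values $z_v(\sigma_i)$. A triple $(t,C,e)$ is \emph{bad} if
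\[
z^t(A_e\cap C)<(1-2\eps)\big(x(A_e\cap C)-\eps/K\big).
\]
For a random seed, this has probability at most $n^{-4}$. The \emph{objective} of $(t,C)$ is $z^t(C)$ plus $T$ times the number of its bad triples. Its expectation is at most $x(C)+Tn^{-3}$. We fix the seed bit by bit so that the conditional expectation of the objective never increases.

\smallskip\noindent\textbf{The output:} Let $\bar z=\frac1T\sum_tz^t$. Summing all objectives and dividing by $T$ shows that $\bar z(V)$ plus the number of bad triples is at most $x(V)+Tn^{-2}\le x(V)+1/n$. Nodes $e$ that occur in a bad triple take the value $1$. Every other node $v$ takes the value $\min\{1,(1+8\eps)\bar z_v\}$. This vector is $O(J)$-dyadic and has the claimed size.

Suppose $e$ is in no bad triple. If $e$ is not crowded in clustering $t$, then summing over the fewer than $K$ clusters that meet $A_e$ gives $z^t(A_e)\ge(1-2\eps)(1-\eps)$. So $\bar z(A_e)\ge(1-2\eps)(1-\eps)^2\ge1-4\eps$. As $(1+8\eps)(1-4\eps)\ge1$, the output is an FDS.

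\smallskip\noindent\textbf{Runtime:} We show that one bit of \emph{all} seeds can be fixed in $O(T)$ rounds. In $T$ rounds, each node tells its neighbors the previous bit of each of its $T$ seeds. Each node then computes its terms of the conditional expectations by enumerating $\poly(n)$ seeds. These terms are exact numbers of $O(\log n)$ bits. In $T$ more rounds, each $e$ sends the terms for $(t,C,e)$ to one node of $A_e\cap C$.

Next, $v$ sends its subtree totals for clustering $t$ to its parent in round $t+\mu_t(v)$. Its children sent theirs one round earlier. Since $t+\mu_t(v)$ is strictly increasing in $t$, each node sends at most one message per round. After $2T$ rounds all centers can decide, and the decisions travel back along the reversed schedule.
\end{proof}

\subsection{Short Labels via Colorings}

The next lemma is Linial's algorithm \cite{Lin92} at distance two. Barenboim and Goldenberg \cite{BG23} implemented it with binary search in $O(\log\Delta\log^* n)$ rounds. We use a wider search.

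\begin{lemma}\label{lem:labels}
If $\Delta\le\log n$, then labels of $O(\log\Delta)$ bits that are distinct within each $N(v)$ can be computed deterministically in $O(\log^* n)$ rounds of \CONGEST.
\end{lemma}
\begin{proof}
Suppose we have such labels with $g=O(\log n)$ bits, starting with the identifiers. Read them as polynomials $P_v$ of degree less than $g$ over $\F_q$, for a prime $q\in(\Db^2g,2\Db^2g]$. A \emph{conflict} of $v$ at $a\in\F_q$ is a pair $(e,u)$ with $u,v\in N(e)$, $u\ne v$, and $P_u(a)=P_v(a)$. In total, $v$ has fewer than $q$ conflicts.

Node $v$ maintains an interval of $\F_q$ with more points than conflicts. It splits the interval into $\lceil\sqrt{\log n}\rceil$ nearly equal parts. Each $e\in N(v)$ reports its number of conflicts in every part, which fits into one message. Then $v$ continues with a part that has more points than conflicts. As $q=O(\log^3n)$, after $O(1)$ rounds $v$ has a point $a$ without conflicts, and it takes the label $(a,P_v(a))$. The new labels are distinct within each $N(e)$ and have $2\log g+O(\log\Delta)$ bits. Repeat this $O(\log^* n)$ times.
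\end{proof}

\subsection{Proofs of Theorems~\ref{thm:n} and~\ref{thm:delta}}

\begin{proof}[Proof of Theorem~\ref{thm:n}]
Let $\eps'$ be a sufficiently small power of two, depending on $\eps$. We may assume that $n$ is large, since otherwise each component can be solved exactly in constant time. Let $X=\log n\log\log n$ and $J=\lceil(X^2/\log\Delta)^{1/3}\rceil$, which lies in $[\log\log n,\log n]$. The algorithm has three parts.
\begin{itemize}
\item \textbf{Part I:} Compute an FDS by Lemma~\ref{lem:lp} with accuracy $\eps'$.
\item \textbf{Part II:} Make it $O(J)$-dyadic by Lemmas~\ref{lem:cluster} and~\ref{lem:sparse} with parameter $\eps'$.
\item \textbf{Part III:} Round it by Lemma~\ref{lem:fds}, with $\eta=\eps'$, $m=O(J)$, and the identifiers as labels.
\end{itemize}
Since $\OPT^*\ge1$, the output has size at most $(1+O(\eps'))(1+\ln\Db)\OPT^*$. The runtime is
\[
O\big(\log^2\Delta+X^2/J+J^2\log\Delta\big)=O\big(\log^2\Delta+X^{4/3}(\log\Delta)^{1/3}\big).
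\]
Finally, $X^{4/3}(\log\Delta)^{1/3}\le\log^2\Delta+X^{8/5}$ by Young's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delta}]
Apply Lemma~\ref{lem:lp} with accuracy $\eps/4$. Then apply Lemma~\ref{lem:fds} with $\eta\in(\eps/16,\eps/8]$ and $m=O(\log(\Delta/\eps))$. If $\Delta\le\log n$, use the labels of Lemma~\ref{lem:labels}. Otherwise the identifiers have $O(\Delta)$ bits and can serve as labels. The ratio is at most $(1+\eps/4)^2(1+\ln\Db)\le(1+\eps)(1+\ln\Db)$. The runtime is
\[
O\big(\eps^{-4}\log^2\Delta+\eps^{-1}\log\Delta\log^2(\Delta/\eps)+\log^* n\big),
\]
which is within the stated bound.
\end{proof}

\section{Lower Bound}\label{sec:lower}

Throughout this section, $d=\Delta$ is sufficiently large and $1\le\rho\le d^{1/10}$. We set
\[
p_0=\frac{20\rho}{d},\qquad C=2+\frac{\rho}{\ln d},\qquad\theta=\frac{2\ln(2000C)}{\ln d}\le1 .
\]
We fix an odd $R$ with $R+1\le\ln d/(5\theta^2)$, so that $R\le\ln^3d$. Labels are taken from $[M]$, where $M=\lceil\exp(d^{2R+3})\rceil$.

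\subsection{Views and Covering Rules}

Identify the nodes of the $d$-regular tree with the words over $[d]$ in which consecutive letters differ. The edge between $w$ and $wi$ has color $i$. A \emph{$t$-view} is a map from the words of length at most $t$ to $[M]$, and $\Omega_t$ is the set of $t$-views. If the edges of a labeled graph are split into $d$ perfect matchings, then each node has a $t$-view. It records the label at the end of each walk $w$ from that node.

For $\omega\in\Omega_t$, let $\omega|_s$ be its restriction to radius $s$. Let $\omega^i\in\Omega_{t-1}$ be the view of the $i$-th neighbor of the root. That is, $\omega^i(w)=\omega(iw)$, where a repeated letter $ii$ cancels. Then $(\omega^i)^i=\omega|_{t-2}$. For $t\ge2$, a $t$-view is the same thing as a view $\bar\omega\in\Omega_{t-2}$ together with views $\omega_1,\dots,\omega_d\in\Omega_{t-1}$ that satisfy $(\omega_i)^i=\bar\omega$.

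We think of a bipartite graph of \emph{sets} and \emph{elements}. Sets have views of odd radius and elements have views of even radius. A \emph{covering rule} is a function $f\colon\Omega_R\to\{0,1\}$ with two properties:
\begin{itemize}
\item $f$ vanishes on views that are not injective, and
\item every injective $\alpha\in\Omega_{R+1}$ has $f(\alpha^i)=1$ for some $i$.
\end{itemize}
Distributions $P_{t-1}$ on $\Omega_{t-1}$ and $P_t$ on $\Omega_t$ are \emph{consistent} if $\omega\sim P_t$ implies $\omega^i\sim P_{t-1}$ for all $i$. The core of the lower bound is the following lemma.

\begin{lemma}\label{lem:hard}
For every covering rule $f$ there are consistent distributions $P_R$ and $P_{R+1}$ with $\E_{P_R}[f]>p_0$.
\end{lemma}

\subsection{The Aligned Coupling}

For $a\in[0,1]^d$ and $u\in(0,1)$, let
\[
\Psi(a)=\prod_{i=1}^d\big(1-a_i^{1+\theta}\big),\qquad\varphi(u)=(1+\theta)u^\theta .
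\]
Then $0\le\Psi\le1$ and $|\Psi(a)-\Psi(a')|\le2\|a-a'\|_1$. Also, $\varphi\le2$ is a probability density on $(0,1)$, and $\int\varphi^2=1+\theta^2/(1+2\theta)\le e^{\theta^2}$.

\begin{lemma}\label{lem:mono}
If $y_1,\dots,y_d\colon(0,1)\to[0,1]$ are nonincreasing, then
\[
\int_0^1\varphi(u)\,\Psi(y_1(u),\dots,y_d(u))\,du\;\ge\;\Psi\Big(\int_0^1y_1,\dots,\int_0^1y_d\Big).
\]
\end{lemma}
\begin{proof}
The functions $1-y_i^{1+\theta}$ are nonnegative and nondecreasing. By Chebyshev's integral inequality, the left side is at least $\prod_i\big(1-\int\varphi\,y_i^{1+\theta}\big)$. We conclude with a classical inequality of Hardy type. The function $Y_i(u)=\int_0^uy_i$ satisfies $Y_i(u)\ge u\,y_i(u)$, so
\[
\int_0^1\varphi\,y_i^{1+\theta}\le\int_0^1(1+\theta)Y_i^\theta\,Y_i'=Y_i(1)^{1+\theta}.\qedhere
\]
\end{proof}

Let $\pi_1,\dots,\pi_d$ be distributions on finite sets, and let $s$ assign a \emph{score} in $[0,1]$ to every outcome. We couple the $\pi_i$ so that the scores are almost monotone functions of one random number. Let $\xi$ be independent noise with density proportional to $e^{-d^2|\xi|}$, so that $\E|\xi|=d^{-2}$. For $u\in(0,1)$, define $\tilde y_i(u)$ by
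\[
\Pr_{\omega_i\sim\pi_i}\big[s(\omega_i)+\xi>\tilde y_i(u)\big]=u .
\]
The \emph{aligned coupling} draws $U$ uniformly from $(0,1)$. Given $U$, it draws the outcomes $\omega_i$ independently, with probabilities proportional to $\pi_i(\omega_i)\exp(-d^2|\tilde y_i(U)-s(\omega_i)|)$.

\begin{lemma}\label{lem:couple}
The aligned coupling has the following properties.
\begin{enumerate}
\item Each $\omega_i$ has distribution $\pi_i$. The probability of $(\omega_1,\dots,\omega_d)$ is within a factor $e^{d^3}$ of $\prod_i\pi_i(\omega_i)$, and it depends continuously on the $\pi_i$ and on $s$.
\item $\E\big[\varphi(U)\,\Psi(s(\omega_1),\dots,s(\omega_d))\big]\ge\Psi\big(\E s(\omega_1),\dots,\E s(\omega_d)\big)-8/d$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Bayes' rule, $(\omega_i,\tilde y_i(U))$ is distributed like $(\omega_i,s(\omega_i)+\xi)$ with $\omega_i\sim\pi_i$. This gives the marginals. Scores differ by at most $1$, so given $U$, the probability of $\omega_i$ is within a factor $e^{d^2}$ of $\pi_i(\omega_i)$. The distribution function of $s(\omega_i)+\xi$ is continuous and strictly increasing. Hence $\tilde y_i(u)$ is continuous in $\pi_i$ and $s$, and dominated convergence completes part 1.

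Let $y_i$ be the nonincreasing quantile function of $s(\omega_i)$. The quantile coupling minimizes the expected distance between two real random variables, so $\int|y_i-\tilde y_i|\le\E|\xi|=d^{-2}$. Therefore $\E|s(\omega_i)-y_i(U)|\le2d^{-2}$. Replacing all $s(\omega_i)$ by $y_i(U)$ thus changes the left side of part 2 by at most $2\cdot2\cdot d\cdot2d^{-2}=8/d$. Now apply Lemma~\ref{lem:mono}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:hard}}

\noindent\textbf{Constructing the distributions:} Suppose we are given scores $s_t\colon\Omega_t\to[0,1]$ for all odd $t\le R$. Let $P_0$ and $P_1$ be uniform. For $2\le t\le R+1$, define $P_t$ as follows. Draw $\bar\omega\sim P_{t-2}$. Then draw each $\omega_i$ from $P_{t-1}$ conditioned on $(\omega_i)^i=\bar\omega$, where
\begin{itemize}
\item for odd $t$, the $\omega_i$ are independent given $\bar\omega$, and
\item for even $t$, they follow the aligned coupling for the scores $s_{t-1}$, using a fresh variable $U_t$.
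\end{itemize}
With independent branches only, this would be the extension of neighborhood distributions used by Bordenave and Caputo \cite{BC15}. The coupling does not affect the marginals. So by induction, $P_{t-1}$ and $P_t$ are consistent, and $P_t$ restricts to $P_{t-2}$. All $P_t$ have full support and depend continuously on the scores.

The map that replaces each $s_t$ by the conditional expectation of $f(\omega)$ given $\omega|_t$, for $\omega\sim P_R$, is therefore a continuous map of a cube to itself. By Brouwer's theorem it has a fixed point. From now on we use these scores, so that
\begin{equation}\label{eq:fix}
s_t(\omega|_t)=\E\big[f(\omega)\;\big|\;\omega|_t\big]\qquad\text{for all odd }t\le R .
\end{equation}
Let $p=\E_{P_R}[f]$, and assume for a contradiction that $p\le p_0$. We regard $\omega|_{-1}$ as carrying no information and put $s_{-1}=p$.

\medskip\noindent\textbf{Labels rarely repeat:} Let $\kappa_t=\max_\omega\big|\ln(|\Omega_t|P_t(\omega))\big|$. Up to a factor $e^{d^3}$, we have $P_t(\omega)=P_{t-2}(\bar\omega)^{1-d}\prod_iP_{t-1}(\omega_i)$. The uniform distributions satisfy this identity exactly. So $\kappa_0=\kappa_1=0$ and $\kappa_t\le d\kappa_{t-1}+d\kappa_{t-2}+d^3$, which gives $\kappa_t\le d^{2t}$. An $(R+1)$-view has at most $d^{R+2}$ nodes. Hence
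\begin{equation}\label{eq:inj}
\Pr_{\alpha\sim P_{R+1}}[\alpha\text{ is not injective}]\le e^{d^{2R+2}}d^{2R+4}/M\le1/d .
\end{equation}

\noindent\textbf{A single element has little influence on a set:} Let $\omega\sim P_R$. For even $t\le R-1$ and $i\in[d]$, define the function $q_{t,i}$ on $\Omega_t$ by
\[
q_{t,i}(\omega^i|_t)=\E\big[f(\omega)\;\big|\;\omega^i|_t\big],
\]
and let $D_i=q_{t,i}(\omega^i|_t)-s_{t-1}(\omega|_{t-1})$. We claim that
\begin{equation}\label{eq:infl}
\sum_i\E|D_i|\le d^{-1/3}/2 .
\end{equation}
The view $\omega^i|_t$ determines $\omega|_{t-1}$, and hence $D_i$. Let $g_i=\operatorname{sgn}D_i-\E[\operatorname{sgn}D_i\mid\omega|_{t-1}]$. By \eqref{eq:fix},
\[
\E|D_i|=\E\big[(f(\omega)-s_{t-1}(\omega|_{t-1}))\operatorname{sgn}D_i\big]=\E[f(\omega)g_i].
\]
Since $t+1$ is odd, the views $\omega^i|_t$ are independent given $\omega|_{t-1}$. Conditionally, the $g_i$ are thus independent, have mean zero, and lie in intervals of length $2$. By Hoeffding's inequality, $\sum_ig_i>2\sqrt{d\ln d}$ has probability at most $d^{-2}$. Also $\sum_ig_i\le2d$ always. So $\sum_i\E|D_i|\le2p\sqrt{d\ln d}+2/d$, and \eqref{eq:infl} follows from $p\le20d^{-9/10}$.

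\medskip\noindent\textbf{Following one element:} Generate $\alpha\sim P_{R+1}$ step by step, as $\alpha|_0,\alpha|_2,\dots$, using the independent variables $U_2,U_4,\dots,U_{R+1}$. For even $t$, define
\[
\mathbf{x}_{t-1}=\big(s_{t-1}(\alpha^i|_{t-1})\big)_{i\in[d]},\qquad
\mathbf{q}_t=\big(q_{t,i}(\alpha|_t)\big)_{i\in[d]},\qquad
H_t=\varphi(U_2)\varphi(U_4)\cdots\varphi(U_t),
\]
where $H_0=1$, and $\mathbf q_t$ is used only for $t\le R-1$. We have $\E H_t=1$ and $\E H_t^2\le e^{\theta^2(R+1)/2}\le d^{1/10}$.

Let $t\le R-1$ be even. Each $\alpha^i$ has distribution $P_R$, and $(\alpha^i)^i|_t=\alpha|_t$. So \eqref{eq:infl} says that $\E\|\mathbf q_t-\mathbf x_{t-1}\|_1\le d^{-1/3}/2$. As $\Psi$ takes values in $[0,1]$, this gives $\E(\Psi(\mathbf q_t)-\Psi(\mathbf x_{t-1}))^2\le d^{-1/3}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:a}
\E[H_t\Psi(\mathbf q_t)]\ge\E[H_t\Psi(\mathbf x_{t-1})]-d^{1/20-1/6}.
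\end{equation}
Now condition on $\alpha|_t$ and $U_2,\dots,U_t$. The entries of $\mathbf x_{t+1}$ are the scores in the aligned coupling that generates $\alpha|_{t+2}$. By \eqref{eq:fix} and the tower property, their conditional means are the entries of $\mathbf q_t$. Part 2 of Lemma~\ref{lem:couple} gives
\begin{equation}\label{eq:b}
\E[H_{t+2}\Psi(\mathbf x_{t+1})]\ge\E[H_t\Psi(\mathbf q_t)]-8/d .
\end{equation}
We chain \eqref{eq:a} and \eqref{eq:b} for $t=0,2,\dots,R-1$. The starting point is $\mathbf x_{-1}=(p,\dots,p)$. Since $dp_0\le20C\ln d$ and $p_0^\theta\le d^{-\theta/2}=1/(2000C)$, we have
\[
\Psi(\mathbf x_{-1})\ge\exp\big(-2dp_0^{1+\theta}\big)\ge d^{-1/50}.
\]
The errors add up to $O(d^{-7/60}\ln^3d)$. Hence $\E[H_{R+1}\Psi(\mathbf x_R)]\ge d^{-1/50}/2$.

On the other hand, $\mathbf x_R=(f(\alpha^i))_{i\in[d]}$. As $f$ is a covering rule, $\Psi(\mathbf x_R)=0$ whenever $\alpha$ is injective. By \eqref{eq:inj} and Cauchy--Schwarz, $\E[H_{R+1}\Psi(\mathbf x_R)]\le d^{1/20-1/2}$. This is a contradiction.\qed

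\subsection{Proof of Theorem~\ref{thm:lower}}

Lifts and Ramsey arguments are standard tools against constant-time algorithms (see, e.g., \cite{GHS13}). We need a version whose cost is only a bounded number of exponentials. Let $N=d^{R+4}|\Omega_{R+1}|$ and $N_0=2dN$.

\begin{lemma}\label{lem:graph}
For every covering rule $f$ there is a simple bipartite graph $G_f$ on $N_0$ nodes, with labels in $[M]$ and with its edges split into $d$ perfect matchings, such that
\begin{enumerate}
\item $G_f$ has a dominating set of size $N_0/d$, and
\item at least $p_0N_0/4$ nodes on the set side have an $R$-view $\omega$ with $f(\omega)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $P_R$ and $P_{R+1}$ from Lemma~\ref{lem:hard}, and start with $N$ sets and $N$ elements. Give the \emph{type} $\omega\in\Omega_R$ to $\lfloor NP_R(\omega)\rfloor$ sets and the type $\alpha\in\Omega_{R+1}$ to $\lfloor NP_{R+1}(\alpha)\rfloor$ elements. At most $2|\Omega_{R+1}|$ nodes remain untyped. A typed node gets the root label of its type, and the others get arbitrary labels. For each color $i$, consistency lets us match every element of type $\alpha$ to a distinct set of type $\alpha^i$. Complete this to a perfect matching arbitrarily.

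If two typed nodes are joined by an edge of color $i$, their types agree on the overlap. Let $v$ be a set with no untyped node within distance $R$. By induction on $j$, each node within distance $R-j$ of $v$ has a $j$-view equal to the restriction of its type. So the $R$-view of $v$ is its type. The number of sets whose view satisfies $f=1$ is therefore at least
\[
Np_0-|\Omega_R|-2|\Omega_{R+1}|d^{R+1}\ge Np_0/2 .
\]

Finally, replace each node $u$ by copies $(u,a)$ for $a\in\mathbb Z_d$, all with the label of $u$. Replace an edge of color $i$ between a set $v$ and an element $e$ by the edges between $(v,a)$ and $(e,a+i)$, for all $a$. This preserves all views and leaves no parallel edges. Every node now has a neighbor with second coordinate $0$, so these $2N$ nodes form a dominating set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that a $\rho$-approximation algorithm takes $\tau\le\ln d/(5\theta^2)-5$ rounds. Let $R\in\{\tau+3,\tau+4\}$ be odd. If nodes have ports, we number them in the order of the neighbors' identifiers. The output of a node then depends only on its radius-$(\tau+1)$ neighborhood, including identifiers.

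\smallskip\noindent\textbf{From the algorithm to covering rules:} Consider an injective $R$-view whose labels are identifiers. In any graph where a node has this view, its radius-$(R-1)$ neighborhood is the corresponding tree. So the view determines the outputs of the root and of its color-$1$ neighbor. Call the view \emph{selected} if at least one of these two nodes joins the dominating set.

For every injective $(R+1)$-view $\alpha$ of identifiers, some $\alpha^i$ is selected. To see this, run the algorithm on this tree, padded with isolated nodes. If the $i$-th neighbor of the root joins, then $\alpha^i$ is selected. Otherwise the root itself joins, and $\alpha^1$ is selected.

Let $\delta=2^{-|\Omega_R|}$ and $L=MN_0^2\,\delta^{-N_0^M}$. Take disjoint pools $I_1,\dots,I_M$ of $L$ identifiers each. Every $\mathbf a\in I_1\times\dots\times I_M$ defines a covering rule $f_{\mathbf a}$: we put $f_{\mathbf a}(\omega)=1$ if $\omega$ is injective and becomes a selected view when each label $j$ is replaced by $\mathbf a_j$. There are at most $1/\delta$ rules, so some rule $f$ equals $f_{\mathbf a}$ for at least a $\delta$ fraction of the tuples.

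\smallskip\noindent\textbf{Assigning unique identifiers:} We use the box argument of Erd\H{o}s \cite{Erd64}. Draw $N_0$ identifiers independently and uniformly from each pool. By $M$ applications of Jensen's inequality, one per coordinate, all $N_0^M$ resulting tuples have rule $f$ with probability at least $\delta^{N_0^M}$. Some identifier is drawn twice with probability less than $MN_0^2/L=\delta^{N_0^M}$. Hence there are sets $S_j\subseteq I_j$ of size $N_0$ with $f_{\mathbf a}=f$ for all $\mathbf a\in S_1\times\dots\times S_M$.

Take $G_f$ from Lemma~\ref{lem:graph}, and give the nodes with label $j$ distinct identifiers from $S_j$. If a set has a view $\omega$ with $f(\omega)=1$, then $\omega$ is injective. The identifiers in its view therefore extend to a tuple of $S_1\times\dots\times S_M$, so this view is selected. The edges of color $1$ form a matching. Thus the algorithm picks at least $p_0N_0/4$ nodes of $G_f$, in any $n$-node network that contains $G_f$ with these identifiers as a union of components.

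\smallskip\noindent\textbf{The hard network:} Repeat this construction with unused identifiers until fewer than $ML$ remain. Give the remaining ones to isolated nodes. The numbers $M$, $|\Omega_{R+1}|$, and $N_0$ are at most $\exp(d^{O(R)})$. Hence $dML\le\exp(\exp(\exp(d^{O(R)})))$, which is at most $n$ because $R\le\ln^3d$. The resulting network has
\[
\OPT\le n/d+ML\le2n/d,
\]
while the algorithm picks at least $p_0(n-ML)/4\ge p_0n/8=2.5\rho n/d$ nodes. This contradicts the ratio $\rho$. Therefore
\[
\tau>\frac{\ln d}{5\theta^2}-5=\Omega\Big(\frac{\log^3d}{\log^2C}\Big).\qedhere
\]
\end{proof}

\section{Conclusions}\label{sec:concl}

For runtimes of the form $g(\Delta)+O(\log^* n)$, the deterministic complexity of approximating MDS with the greedy ratio is $g(\Delta)=\Theta(\log^3\Delta)$. Our hard networks are regular apart from isolated nodes, and on such networks random sampling achieves this ratio in expectation in $O(1)$ rounds. The lower bound is thus a bound on deterministic rounding. In particular, the recent speedup for matchings \cite{GG26} has no analogue for MDS.

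We have not determined the complexity as a function of $n$. Theorem~\ref{thm:lower} needs $n$ to be very large compared to $\Delta$, and Theorem~\ref{thm:n} shows that it fails for small $n$. We do not know whether the additive $\tilde O(\log^{8/5}n)$ can be reduced to $\tilde O(\log n)$. For $\Delta=n^{\Omega(1)}$, our rounding takes only $\tilde O(\log^{5/3}n)$ rounds. Any faster deterministic \CONGEST algorithm for the fractional problem would therefore also improve the bound $O(\log^2n)$.

\end{document}
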